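# The Lorentzian Calderón problem without smallness or curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map of a wave equation determines a smooth time-dependent Lorentzian metric, together with the vector and scalar potentials, up to gauge, provided the medium starts in a known stationary state. Afterwards the coefficients are arbitrary: caustics, trapped light rays and nonconvex boundaries are allowed. The region recovered is the whole causal past of the boundary, which is optimal. For self-adjoint operators, with no stationarity, we prove uniqueness from local data near a strictly null-convex boundary point, and globally under a convex foliation condition.

## 1. Introduction

### 1.1. The problem

All coefficients are smooth. Let $g$ be a metric of signature $(-,+,\dots,+)$ in dimension $m\ge3$. A *wave operator* is an operator

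$$P=P_{g,A,q}=|g|^{-1/2}(\partial_\mu+A_\mu)\,|g|^{1/2}g^{\mu\nu}(\partial_\nu+A_\nu)+q$$

on $\mathbb C^d$-valued functions, where $A_\mu$ and $q$ are complex $d\times d$ matrices. Every operator $g^{\mu\nu}\partial_\mu\partial_\nu+B^\mu\partial_\mu+C$ has this form for a unique pair $(A,q)$. We write $\Box_g$ for the scalar operator $P_{g,0,0}$. For Minkowski $g$ and $d=1$, $P$ is, up to signs, the relativistic Schrödinger operator of Krishnan and Vashisth [KV].

A *cylinder* is a spacetime $M=\mathbb R\times N$, where $N$ is compact and connected with nonempty boundary, and both $dt$ and $\partial M$ are timelike. No uniformity in $t$ is assumed, so finite observation times are included by reparametrizing $t$. Given $f\in C_c^\infty(\partial M)$, solve $Pu=0$ with $u|_{\partial M}=f$ and $u=0$ for $t\ll0$ [H, §24.1]. The Dirichlet-to-Neumann map is

$$\Lambda f=(\partial_\nu+A(\nu))u|_{\partial M},$$

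where $\nu$ is the outward unit normal. It depends only on the operator in the *visible region* $V=J^-(\partial M)$.

An *equivalence* from $P_1$ to $P_2$ is a diffeomorphism $F$ together with a $GL_d(\mathbb C)$-valued function $\alpha$ such that, for some function $\lambda>0$,

$$P_1(\alpha\,u\circ F)=\lambda\alpha\,(P_2u)\circ F\qquad\text{for all }u .$$

Writing $\lambda=c^{4/(m-2)}$ with $c>0$, and $\alpha=c\theta$, this means

$$F^*g_2=\lambda g_1,\qquad F^*A_2=\theta^{-1}A_1\theta+\theta^{-1}d\theta,\qquad F^*q_2=\lambda^{-1}\big(\theta^{-1}q_1\theta+c^{-1}\Box_{g_1}c\big).\tag{1.1}$$

The equivalence is *trivial* on a set if $F=\mathrm{id}$, $\alpha=I$, $c=1$ and $dc=0$ there. Equivalences that are trivial on $\partial M$ preserve $\Lambda$. The Lorentzian Calderón problem asks whether they are the only obstruction to uniqueness.

### 1.2. Previous results

Time-independent metrics are determined by the boundary control method [BK, KKL]. That method rests on Tataru's unique continuation theorem [T] and extends to coefficients analytic in time [E]. For smooth time dependence, the required unique continuation fails [Al].

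When $g$ is known, time-dependent lower order terms have been recovered:

- in Minkowski space [St, Sa, KV];
- on products with an invertible geodesic ray transform [FIKO];
- under curvature bounds [AFO, GO];
- under a smooth foliation by null cones [FO].

For an unknown smooth time-dependent metric, Stefanov and Yang [SY] determined boundary jets and the lens relation. The strongest interior result is due to Oksanen, Rakesh and Salo [ORS2], following their rigidity theorem [ORS1]. They compare two globally hyperbolic, compactly supported perturbations of the Minkowski metric, one of which is $C^2$-small. More generally, that metric must carry caustic-free plane waves whose phases give global coordinates and satisfy a spanning condition. A separable, conformally static class is treated in [CJLT].

General geometries have been accessible only for nonlinear equations [KLU]. The counterexamples of [OS] show that one cannot expect to recover the entire cylinder in general.

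### 1.3. New results

Call $P$ *stationary for $t\le0$* if, for $t\le 0$, its coefficients are independent of $t$ and $\partial_t$ is timelike.

**Theorem 1.** *Let $P_1,P_2$ be wave operators on cylinders $(M,g_1)$ and $(M,g_2)$. Suppose that they coincide and are stationary for $t\le0$. If $\Lambda_1=\Lambda_2$, then there is an equivalence from $V_1$ onto $V_2$ that is trivial on $\partial M$.*

The initial state need not be known when $P_j=\Box_{g_j}$ and $g_j=-dt^2+h_j$ for $t\le0$, with $h_j$ independent of $t$. In that case the data for $t\le0$ identify $(N,h_j)$ by [BK, KKL].

The next two theorems assume no stationarity. Call a function $\rho$ *null-convex at $p$* if $g(d\rho,d\rho)>0$ at $p$ and

$$\nabla^2\rho(Y,Y)>0\quad\text{for all null }Y\in T_pM\setminus0\text{ with }d\rho(Y)=0 .$$

This condition is conformally invariant. The boundary is *strictly null-convex at $p$* if a defining function that is negative in the interior is null-convex at $p$.

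In Theorems 2 and 3, $P_1,P_2$ are formally self-adjoint wave operators on cylinders $M_j=\mathbb R\times N_j$ with $\partial N_1=\partial N_2$. Self-adjointness means $A^*=-A$ and $q^*=q$, which covers electromagnetic and Yang–Mills potentials.

**Theorem 2 (local data).** *Let $\partial M_1$ be strictly null-convex at $p$, and let $\Gamma\subset\partial M_1$ be any open neighbourhood of $p$. Suppose that $\Lambda_1f=\Lambda_2f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$. Then there is an equivalence between neighbourhoods of $p$ in $M_1$ and $M_2$, trivial on the boundary.*

**Theorem 3 (convex foliations).** *Let $\rho\in C^\infty(M_1)$ be null-convex at every point of $W=\{\rho>0\}$, with $\{\rho\ge\kappa\}$ compact for all $\kappa>0$. If $\Lambda_1=\Lambda_2$, there is an equivalence from $W$ onto an open subset of $M_2$, trivial on the boundary. If $W$ contains a slice $\{t=t_0\}$, the equivalence extends to $W\cup(V_1\cap\{t>t_0\})$.*

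No convexity is required of $M_2$. For an example, take $N_1\subset\mathbb R^{m-1}$, $y_0\notin N_1$ and $\rho=|y-y_0|^2-t^2/2$. It suffices that $g_1$ be $C^1$-close to the Minkowski metric on the compact set $\overline W$.

**Addendum.** *In Theorems 1–3, if $P_j=\Box_{g_j}$, then $F$ is an isometry. If $(M_1,g_1)=(M_2,g_2)$, then $F=\mathrm{id}$ and $c=1$, so $(A,q)$ is determined up to the usual gauge.*

**Theorem 4.**

*(a) Let $g_1,g_2$ be globally hyperbolic metrics on $\mathbb R^m$ that are Minkowski outside $Q=[-T,T]\times\{|y|\le1\}$. Suppose that the smooth solutions of $\Box_{g_j}u=0$ in $Q$ have the same set of Cauchy data on $\partial Q$. Then $g_1=F^*g_2$ for a diffeomorphism $F$ equal to the identity outside $Q$.*

*(b) Let $N$ be closed and connected, and let $P_1,P_2$ be wave operators on $\mathbb R\times N$ for which $dt$ is timelike. Suppose that they coincide and are stationary for $t\le0$. Let $\mathcal O=\mathbb R\times\omega$, with $\omega\ne\emptyset$ open, and suppose that $P_1=P_2$ and $\partial_t$ is timelike on $\mathcal O$. If the retarded solutions of $P_ju=f$ agree on $\mathcal O$ for all $f\in C_c^\infty(\mathcal O)$, then there is an equivalence from $J_1^-(\mathcal O)$ onto $J_2^-(\mathcal O)$, trivial on $\mathcal O$.*

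Part (a) removes the smallness assumption from the semiglobal theorem of [ORS2]. Part (b) recovers a spacetime from linear measurements near a single observer.

We do not treat the case in which there is neither an initial period of agreement nor a convex foliation. We prove no stability estimates, and we use more data than the formally determined set in [ORS2].

### 1.4. Method

The proof is by layer stripping. However complicated the geometry, the *first* signal from a point to an observer follows an achronal light ray. This supplies waves that have one smooth front near the point and vanish on one side of it. We show that their tails extend as smooth solutions across the front. The phases, amplitudes and tails then satisfy a closed system of wave equations, and unique continuation for that system identifies the operators in the next layer.

Several ingredients come from earlier work. Combining progressing waves with weighted estimates develops the Bukhgeim–Klibanov method as in [RS, KRS]. Using phases as coordinates, and controlling the metric by finitely many eikonal equations, are ideas of [ORS2]. Sources like those in Lemma 4.3 appear in [FO]. Earliest observation sets come from [KLU], and the choice of a spacelike contact point from [CG, Sb]. Theorems 2 and 3 are modelled on the Riemannian results of [SUV]. The closed local system, the extension of the tails and the resulting continuation argument are new.

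## 2. Standard tools

In Sections 2–6, spacetimes are time-oriented and have no boundary. We write $x\le z$ for $z\in J^+(x)$.

**Causality** [ON, Chs. 10, 14]. In a globally hyperbolic spacetime:

- The relation $\le$ is closed and the sets $J^+(x)\cap J^-(z)$ are compact.
- Points have arbitrarily small causally convex neighbourhoods. A causal curve that stays in a compact set has endpoints.
- Distinct points $x\le z$ are joined by a causal geodesic, which can be chosen timelike if $z\in I^+(x)$.
- $\partial J^+(x)=J^+(x)\setminus I^+(x)$. A causal curve from $x$ to a point of this set is an unbroken null geodesic with no interior point conjugate to $x$. We call it a *generator*.

**Green operators** [BGP]. On such a spacetime $P$ has unique continuous Green operators $G^\pm:C_c^\infty\to C^\infty$. They satisfy $PG^\pm f=G^\pm Pf=f$ and $\operatorname{supp}G^\pm f\subset J^\pm(\operatorname{supp}f)$. Any distributional solution of $Pu=f$ supported in $J^\pm$ of a compact set equals $G^\pm f$. Moreover $(G_P^+)^*=G^-_{P^*}$.

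We will use distributions in $(x,s)$, $s\in\mathbb R$, that become smooth in $x$ when tested in $s$. The operators $P$ and $G^\pm$ act in $x$, after such testing.

**Caps.** Suppose two metrics agree at $p$. Choose coordinates $(t,y)$ centred at $p$ in which they are Minkowski at $p$. A *cap* is a set

$$X=\{-\varepsilon<t<\varepsilon-|y|/2\}$$

with $\varepsilon$ small. For both metrics, $X$ is globally hyperbolic, its null geodesics are achronal, and the Cauchy problem with data on its base $\{t=-\varepsilon\}$ is well posed. In a globally hyperbolic spacetime, small caps are causally convex, so their Green operators are restrictions of the ambient ones.

**Unique continuation.** Call $\rho$ *admissible at $p$* if $d\rho(p)$ is timelike or $\rho$ is null-convex at $p$.

**Lemma 2.1** (Hörmander [H, §§28.2–28.3]). *Let $\rho$ be admissible at $p$. Every neighbourhood $B$ of $p$ contains a neighbourhood $B'$ with the following property. If $w$ is a smooth function on $B$ with values in a separable Hilbert space, and*

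$$|g^{\mu\nu}\partial_\mu\partial_\nu w|\lesssim|w|+|\partial w|,\qquad w=0\ \text{ on }\{\rho>\rho(p)\},$$

*then $w=0$ on $B'$.*

The Hilbert-valued statement follows by summing the scalar Carleman estimate over an orthonormal basis.

## 3. Local rigidity

Let $H$ be the Heaviside function. A *front* for $P$ at $p$ is a triple of smooth germs: $\varphi(x)\in\mathbb R$ and $a(x)\in GL_d(\mathbb C)$ at $p$, and $v(x,s)\in\mathbb C^{d\times d}$ at $(p,0)$. We require that $\varphi(p)=0$, $d\varphi\neq0$, $g(d\varphi,d\varphi)=0$, and

$$P\big(a\,\delta(s-\varphi)+v\,H(s-\varphi)\big)=0,\qquad Pv=0. \tag{3.1}$$

The equation $Pv=0$ is required on *both* sides of $s=\varphi$. Equivalences take fronts to fronts.

Write $P=g^{\mu\nu}\partial_\mu\partial_\nu+B^\mu\partial_\mu+C$, and set

$$\Theta=(g^{\mu\nu}\partial_\mu\partial_\nu\varphi)I+B^\mu\partial_\mu\varphi,\qquad \mathcal Tw=2g(d\varphi,d_xw)+\Theta w .$$

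For any distribution $e$ on $\mathbb R$, the eikonal equation gives

$$P\big(w\,e(s-\varphi)\big)=(Pw)\,e(s-\varphi)-(\mathcal Tw)\,e'(s-\varphi).\tag{3.2}$$

Hence (3.1) gives $\mathcal Ta=0$ and $Pa=(\mathcal Tv)|_{s=\varphi}$, that is,

$$\Theta=-2g(d\varphi,da)\,a^{-1},\qquad Pa=\big(2g(d\varphi,d_xv)+\Theta v\big)\big|_{s=\varphi}.\tag{3.3}$$

These are usually read as transport equations for $a$ and $v$. We read them as wave equations for $\varphi$ and $a$.

**Lemma 3.1.** *Let $P_1=P_2$ on $U=\{\rho>\rho(p)\}$, where $\rho$ is admissible at $p$. Suppose that for every $\xi$ in a nonempty open set of null directions at $p$, there are fronts $(\varphi_j,a_j,v_j)$ for $P_j$ that agree for $x\in U$ and have $d\varphi_j(p)\parallel\xi$. Then there is an equivalence from $P_1$ to $P_2$ near $p$, trivial on $U$.*

*Proof.* Since $m\ge3$, a quadratic form that vanishes on an open piece of the null cone in $T_p^*$ is a multiple of $g^{-1}(p)$. We can therefore choose finitely many of the given directions, $\xi^1,\dots,\xi^K$, such that:

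- $\xi^1,\dots,\xi^m$ form a basis;
- every quadratic form vanishing at all the $\xi^k$ is a multiple of $g^{-1}(p)$.

Denote the corresponding fronts by $(\varphi_j^k,a_j^k,v_j^k)$.

For each $j$ we make three changes. We use $\varphi_j^1,\dots,\varphi_j^m$ as coordinates. We conjugate $P_j$ by $a_j^1$. We divide it by $|g_j(d\varphi_j^1,d\varphi_j^2)|$, which is nonzero because nonparallel null covectors are not orthogonal. These changes agree on $U$ for $j=1,2$. So it suffices to prove $P_1=P_2$ near $p$ under the normalization

$$\varphi_j^k=x^k\quad(k\le m),\qquad a_j^1=I,\qquad g_1^{12}=g_2^{12}=\pm1 .$$

Write $\Delta f=f_1-f_2$. Fix a small interval $S\ni0$, and a neighbourhood of $p$ on which all phases take values in $S$. Put

$$w(x)=\big(\Delta\varphi^k(x),\ \Delta a^k(x),\ \Delta v^k(x,\cdot)\big)_{k\le K},\qquad E=|w|+|\partial_xw|,$$

where $\Delta v^k(x,\cdot)$ is measured in $H^1(S)$. We show that $E$ bounds the differences of all coefficients pointwise.

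Let $h=\Delta g^{-1}$. Then $h^{12}=0$, and the eikonal equations give

$$h(d\varphi_1^k,d\varphi_1^k)=g_2(d\varphi_2^k,d\varphi_2^k)-g_2(d\varphi_1^k,d\varphi_1^k)=O(E).$$

The linear map $h\mapsto\big(h^{12},(h(d\varphi_1^k,d\varphi_1^k))_k\big)$ is injective at $p$, and hence uniformly injective near $p$. Thus $h=O(E)$.

The first equation in (3.3) now gives $\Delta\Theta^k=O(E)$. For $k\le m$ we have $\Theta^k=B^k$, so $\Delta B=O(E)$.

Since $H^1(S)\subset L^\infty(S)$,

$$|v_1^k(x,\varphi_1^k)-v_2^k(x,\varphi_2^k)|\lesssim\sup_S|\Delta v^k(x,\cdot)|+|\Delta\varphi^k|\lesssim E,$$

and the same holds for $d_xv^k$. The second equation in (3.3) therefore gives $\Delta(Pa^k)=O(E)$. Since $P_ja_j^1=C_j$, we obtain $\Delta C=O(E)$.

Let $L=g_1^{\mu\nu}\partial_\mu\partial_\nu$. All coefficient differences are $O(E)$, and the coefficients do not depend on $s$. Hence the relations $\Delta\Theta^k=O(E)$, $\Delta(Pa^k)=O(E)$ and $\Delta(Pv^k)=0$ imply

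$$|L\Delta\varphi^k|+|L\Delta a^k|+\|L\Delta v^k\|_{H^1(S)}\lesssim E .$$

So $|Lw|\lesssim|w|+|\partial w|$, and $w=0$ on $U$. By Lemma 2.1, $E=0$ near $p$. Thus $P_1=P_2$ there. ∎

## 4. First arrivals

In this section $(M,g)$ is globally hyperbolic. Call $z$ *regular for $x$* if there is a generator $\gamma:[0,1+\varepsilon]\to\partial J^+(x)$ with $\gamma(0)=x$ and $\gamma(1)=z$. Regular points are dense in $\partial J^+(x)$.

For a short future timelike curve $\mu$ with $\mu(0)=z$, define the *arrival time*

$$\varphi(y)=\inf\{s:y\le\mu(s)\},\qquad y\in M,$$

with $\inf\emptyset=+\infty$. It is nondecreasing along all future causal curves in $M$.

**Lemma 4.1.** *Let $z$ be regular for $x$.*

*(a) Near $z$, the set $\partial J^+(x)$ is the diffeomorphic image under $\exp_x$ of an open piece of the null cone, and it consists of regular points.*

*(b) Near $\gamma([0,1))$, the function $\varphi$ is smooth with nonzero null gradient. On $\gamma([0,1))$ it vanishes and its gradient is tangent to $\gamma$.*

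*Proof.* Since $\gamma(1+\varepsilon)\notin I^+(x)$, the geodesic $\gamma$ is the only causal curve from $x$ to $z$, and these points are not conjugate. So for $(x',z')$ near $(x,z)$ there is a smooth vector $Y(x',z')$ near $\dot\gamma(0)$ with $\exp_{x'}Y=z'$. Put $\sigma=g(Y,Y)$.

If $x_k\le z_k$ converge to $x$ and $z$, then causal geodesics joining them stay in a compact set. They subconverge to a causal geodesic from $x$ to $z$, which must be $\gamma$. Hence, near $(x,z)$,

$$x'\le z'\iff\sigma(x',z')\le0,\qquad z'\in I^+(x')\iff\sigma(x',z')<0 .$$

Applying this at $z$ and at $\gamma(1+\varepsilon/2)$ proves (a).

By the Gauss lemma, $d_{x'}\sigma=-2Y^\flat$ and $\partial_s\sigma(x,\mu(s))|_{s=0}=2g(\dot\gamma(1),\dot\mu(0))<0$. So near $x$, the function $\varphi(x')$ is the smooth root of $\sigma(x',\mu(s))=0$. Its differential is a nonzero multiple of the null covector $Y^\flat$. The same argument applies at $\gamma(\tau)$ for $0<\tau<1$, because $z$ is regular for that point too. ∎

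**Lemma 4.2.** *If an open set $Z$ meets $\partial J^+(x)$ and $J^+(x)\cap Z=J^+(x')\cap Z$, then $x=x'$.*

*Proof.* By Lemma 4.1(a), $Z$ contains segments of two generators that leave $x$ in different directions. Both segments lie in $\partial J^+(x')$. A causal curve from $x'$ to the start of either segment, followed by that segment, must be an unbroken null geodesic. So $x'$ lies on both maximally extended geodesics.

Suppose $x\ne x'$. By causality, the same one of these two points comes first on both geodesics. Follow one geodesic from the first point to the second, and then follow the other into $Z$. This is a broken causal curve from the first point to the boundary of its future, which is impossible. ∎

**Lemma 4.3.** *In the setting of Lemma 4.1, let $t$ be a smooth temporal function and let $y\in\gamma((0,1))$. Let $\beta\ge0$ be smooth, with $\beta(y)>0$ and support sufficiently close to $y$. Set*

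$$u=G^-\big(\beta\,\delta'(s-\varphi)I\big).$$

*Then for some $t_-<t(x)$, on $\{t>t_-\}\times\mathbb R$ we have*

$$u=a\,\delta(s-\varphi)+b\,H(s-\varphi)+R. \tag{4.1}$$

*Here $a,b,R$ are smooth, $a$ is independent of $s$, and:*

- *$a$ and $b$ are supported in the beam $\mathcal C$ of past-directed rays of $\varphi$ (integral curves of $\nabla\varphi$) starting in $\operatorname{supp}\beta$;*
- *$R=0$ where $s<\varphi$;*
- *on each ray that meets $\{\beta>0\}$, the matrix $a$ is invertible at times earlier than $\operatorname{supp}\beta$.*

*Proof.* Extend $\gamma$ slightly to the past, to a time below $t_-$, staying in the region where $\varphi$ is smooth. If $\operatorname{supp}\beta$ is small, the corresponding part of $\mathcal C$ lies in that region. Along the rays solve

$$\mathcal Ta_0=-\beta I,\qquad \mathcal Ta_{k+1}=Pa_k,$$

with zero data in the future. All $a_k$ are supported in $\mathcal C$. Put $a=a_0$. By Borel's lemma choose $b\sim\sum_{k\ge1}a_k(s-\varphi)^{k-1}/(k-1)!$, also supported in $\mathcal C$. By (3.2), $u_0=a\delta(s-\varphi)+bH(s-\varphi)$ satisfies

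$$Pu_0=\beta\delta'(s-\varphi)I+r,$$

where $r$ is smooth and supported in $\{x'\in\mathcal C,\ \varphi(x')\le s\}$.

Multiply $u_0$ by a cutoff $\chi(t)$, equal to $1$ for $t\ge t_-$, so that its support in $M$ is compact. The identity $\chi u_0=G^-P(\chi u_0)$ then gives (4.1) on $\{t>t_-\}$, with $R=-G^-(\chi r)$. This function is smooth. It vanishes for $s<\varphi$ because $\{\varphi\le s\}$ contains its causal past.

Finally, $a$ is the integral along the ray of $\beta$ times an invertible transport matrix. That matrix is nearly constant on the small set $\operatorname{supp}\beta$. Since $\beta\ge0$, the integral is invertible when the ray meets $\{\beta>0\}$. ∎

Near $x$, the term $R$ can be absorbed into $bH(s-\varphi)$.

Let $\mathcal E(x)$ denote the distribution $f\mapsto(G^-f)(x)$. Test (4.1) at $x$ against a narrow bump in $s$ that equals $1$ at $0$. The result is close to $a(x)$, so it is invertible. Thus, for open $Z$,

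$$\mathcal E(x):C_c^\infty(Z)\to\mathbb C^d\ \text{ is onto whenever }Z\text{ meets }\partial J^+(x).\tag{4.2}$$

In particular, $\partial J^+(x)\subset\operatorname{supp}\mathcal E(x)\subset J^+(x)$.

A *tube* is an open set $Z\cong\mathbb R\times\omega$ whose *lines* $\mathbb R\times\{y\}$ are future timelike. Suppose every line starts outside $J^+(x)$. Then $J^+(x)\cap Z$ consists of the points that lie at or after a point of $\operatorname{supp}\mathcal E(x)$ on the same line. Under this assumption, therefore,

$$\operatorname{supp}\mathcal E(x)\cap Z\ \text{ determines }\ J^+(x)\cap Z. \tag{4.3}$$

The assumption holds for every $x$ if the lines are past-inextendible.

## 5. Crossing a hypersurface

To apply Lemma 3.1, we must extend the tails of the waves (4.1) as solutions across $s=\varphi$, consistently for the two operators. We do this in two situations.

**Lemma 5.1.** *Let $P_1=P_2$ on the past side $U$ of a spacelike hypersurface through $p$. Suppose that for every $\xi$ in a nonempty open set of null directions at $p$, there are solutions*

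$$u_j=a_j\delta(s-\varphi_j)+b_jH(s-\varphi_j)$$

*of $P_ju_j=0$ near $(p,0)$ that agree for $x\in U$. Here $a_j(x)$ and $b_j(x,s)$ are smooth and $a_j(p)$ is invertible. The phase $\varphi_j$ has nonzero null gradient, is nondecreasing to the future, and satisfies $\varphi_j(p)=0$ and $d\varphi_j(p)\parallel\xi$. Then the conclusion of Lemma 3.1 holds.*

*Proof.* On $U$, near $p$, we have $\varphi_1=\varphi_2$ and $a_1=a_2$, and also $b_1=b_2$ for $s\ge\varphi_1$. Choose a small cap in coordinates with $U=\{t<0\}$. For each small $s$, solve $P_jv_j=0$ in the cap, with the Cauchy data of $b_1(\cdot,s)$ on the base. Then $v_j$ is smooth in $(x,s)$, and $v_1=v_2$ on $U$.

The set $\{\varphi_j<s\}$ contains its causal past in the cap. On this set, $b_j$ solves the same equation as $v_j$ and has the same data on the base. Hence $v_j=b_j$ there. So the triples $(\varphi_j,a_j,v_j)$ are fronts, and Lemma 3.1 applies. ∎

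**Lemma 5.2.** *Let $P_1=P_2$ on $U=\{\rho>\rho(p)\}$, where $\rho$ is null-convex at $p$. Suppose that in a small cap $X$ at $p$ we have $G_1^\pm f=G_2^\pm f$ on $U\cap X$, for all $f\in C_c^\infty(U\cap X)$ and both signs. Then the conclusion of Lemma 3.1 holds.*

*Proof.* We work in $X$ and take $\rho(p)=0$.

*The rays.* For a future null direction $Y$ at $p$, let $\gamma_j$ be the $g_j$-geodesic in that direction, parametrized by $t$. If $d\rho(Y)=0$, then $(\rho\circ\gamma_j)''(0)>0$. Hence there are a small $\kappa>0$ and a nonempty open set of nearly tangent directions $Y$, with $d\rho(Y)>0$, such that

$$\gamma_j\big([-2\kappa,-\kappa]\cup(0,3\kappa]\big)\subset U,\qquad j=1,2 .$$

Fix such a direction. Then $\gamma_1=\gamma_2$ on $[0,3\kappa]$.

*The advanced waves.* Let $\varphi_j$ be the arrival times at a common timelike curve through $\gamma_1(3\kappa)$. They agree near $\gamma_1(2\kappa)$, since there they are computed from geodesics in $U$. Apply Lemma 4.3 with $x=\gamma_j(-3\kappa)$ and the same $\beta$, supported near $\gamma_1(2\kappa)$. We get waves

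$$u_j=G_j^-f=a_j\delta(s-\varphi_j)+b_jH(s-\varphi_j)+R_j$$

with the same source $f$. Thus $u_1=u_2$ on $U$.

Let $\mathcal S=\{-2\kappa\le t\le-\kappa\}$, and take $\operatorname{supp}\beta$ so small that $\mathcal C_j\cap\mathcal S\subset U$ for $j=1,2$. Consider a point $x\in\mathcal C_1\cap\mathcal S$ with $a_1(x)\ne0$. The distribution $u_2(x,\cdot)=u_1(x,\cdot)$ is singular at $s=\varphi_1(x)$. Hence $x\in\mathcal C_2$ and $\varphi_2(x)=\varphi_1(x)$. Such points are dense, so $\varphi_1=\varphi_2$ on $\mathcal C_1\cap\mathcal S$.

*The retarded waves.* Choose $\chi(t)$ equal to $0$ for $t\le-2\kappa$ and to $1$ for $t\ge-\kappa$. Set

$$w=a_1\delta(s-\varphi_1)-b_1H(\varphi_1-s),\qquad f^+=[P_1,\chi]w .$$

The source $f^+$ is supported where $x\in\mathcal C_1\cap\mathcal S\subset U$ and $s\le\varphi_1(x)=\varphi_2(x)$. Consequently $G_1^+f^+=G_2^+f^+$ on $U$. Since $\varphi_j$ is nondecreasing to the future, $G_j^+f^+$ vanishes near $p$ for $s>\varphi_j$.

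The difference $[P_j,\chi]u_j-f^+$ is smooth. Indeed, it is supported in $\mathcal S$. On $U$ it equals $[P_1,\chi](b_1+R_1)$, and outside $\mathcal C_1\cup\mathcal C_2$ both terms are smooth.

Define

$$v_j=\chi u_j-G_j^+f^+=G_j^+f+G_j^+\big([P_j,\chi]u_j-f^+\big).$$

The second equality holds because $\chi u_j$ has compact support in $X$. Near $p$ we have $G_j^+f=0$, so $v_j$ is smooth there and $P_jv_j=0$. The first expression shows that $v_j=u_j$ near $p$ for $s>\varphi_j$, and that $v_1=v_2$ on $U$.

So the triples $(\varphi_j,a_j,v_j)$ are fronts that agree on $U$, and Lemma 3.1 applies. ∎

## 6. Global continuation

Throughout this section we assume:

> **(H)** The spacetimes $M_1,M_2$ are globally hyperbolic and contain a common tube $\mathcal O$ whose lines are past-inextendible in both. On $\mathcal O$ we have $P_1=P_2$, and $G_1^-f=G_2^-f$ for all $f\in C_c^\infty(\mathcal O)$.

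Put $V_j=J_j^-(\mathcal O)$, an open set. Let $D$ be the union of all open sets $B\subset V_1$ that admit an equivalence $(F,\alpha)$ onto an open subset of $M_2$ with

$$G_1^-f=\alpha\,(G_2^-f)\circ F\ \text{ on }B,\qquad\text{for all } f\in C_c^\infty(\mathcal O).\tag{6.1}$$

By (4.3), any such equivalence satisfies

$$J_1^+(x)\cap\mathcal O=J_2^+(F(x))\cap\mathcal O.\tag{6.2}$$

By Lemma 4.2, the points $x$ and $F(x)$ determine each other. By (4.2), $\alpha(x)$ is then unique. The local equivalences therefore glue to a single equivalence from $D$ onto an open subset of $V_2$. It is trivial on $\mathcal O\subset D$. It preserves time orientation, because the sets in (6.2) strictly decrease along future timelike curves.

**Proposition 6.1.** *Let $p\in V_1$, let $\rho$ be a smooth function near $p$, and suppose that $U=\{\rho>\rho(p)\}\subset D$. Then $p\in D$ in each of the following cases.*

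*(A) The covector $d\rho(p)$ is timelike and $U$ is the past side.*

*(B) The function $\rho$ is null-convex at $p$, and for both signs*

$$G_1^\pm(\lambda\alpha\,f\circ F)=\alpha\,(G_2^\pm f)\circ F\ \text{ on }U,\qquad\text{for all } f\in C_c^\infty(F(U)).\tag{6.3}$$

*Proof. Step 1: the corresponding point.* In both cases there is a future timelike curve $\eta:[0,1]\to M_1$ with $\eta(1)=p$ and $\eta([0,1))\subset U$. Take $z\in J_1^+(p)\cap\mathcal O$. By (6.2), the curve $F\circ\eta$ stays in the compact set $J_2^+(F(\eta(0)))\cap J_2^-(z)$. So it has a future endpoint $p'$. Since $\le$ is closed, $J_1^+(p)=\bigcap_{\tau<1}J_1^+(\eta(\tau))$, and similarly for $p'$. Hence

$$J_1^+(p)\cap\mathcal O=J_2^+(p')\cap\mathcal O .$$

Let $\Sigma$ be the boundary of this set in $\mathcal O$.

*Step 2: smooth extension of $(F,\alpha)$.* Choose $z_0\in\Sigma$ regular for $p$. A short piece of its generator, with $z_0$ in its interior, lies in $\Sigma$. As in Lemma 4.2, this piece is part of a generator from $p'$. So $z_0$ is regular for $p'$ too. By Lemma 4.1(a), a small cross-section $\Sigma_0$ of $\Sigma$ through $z_0$ parametrizes an open set of null directions at $p$, and also one at $p'$.

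For $z\in\Sigma_0$, let $\varphi_j^z$ be the arrival time in $M_j$ at a short piece of the line through $z$. By (6.2), $\varphi_1^z=\varphi_2^z\circ F$ on $D$. Linear independence of $m$ null directions is an open and dense condition. We can therefore choose $z_1,\dots,z_m\in\Sigma_0$ so that the maps

$$\Phi_j=(\varphi_j^{z_1},\dots,\varphi_j^{z_m})$$

are charts on neighbourhoods $B_1$ of $p$ and $B_2$ of $p'$. Shrink $B_1$ so that $\widehat F=\Phi_2^{-1}\circ\Phi_1$ is defined on $B_1$ and $U\cap B_1$ is connected.

For $x\in U\cap B_1$, we have $F(x)=\widehat F(x)$ if and only if $F(x)\in B_2$. The set of such $x$ is thus open and closed in $U\cap B_1$. It contains $\eta(\tau)$ for $\tau$ near $1$. Hence $F=\widehat F$ on $U\cap B_1$.

For each $z\in\Sigma_0$, apply Lemma 4.3 in both spacetimes with the same $\beta$, supported in $\mathcal O$ near the common piece of the generator. The two sources coincide. By (6.1), the resulting waves satisfy

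$$u_1^z=\alpha\,u_2^z\circ F\quad\text{on }D.\tag{6.4}$$

Comparing the coefficients of $\delta$ for $z=z_0$ gives $\alpha=a_1(a_2\circ\widehat F)^{-1}$ on $U$ near $p$. So $\alpha$ has a smooth invertible extension near $p$. Likewise $\lambda=\frac1m\operatorname{tr}_{g_1}\widehat F^*g_2$ extends smoothly. It is positive at $p$, because $\widehat F^*g_2=\lambda g_1$ is nondegenerate there.

*Step 3: an equivalence near $p$.* Transport $P_2$ to a neighbourhood of $p$ by these extensions. The result is a wave operator equal to $P_1$ on $U$. In case (A), apply Lemma 5.1 to the waves (6.4). In case (B), apply Lemma 5.2, whose hypothesis follows from (6.3). We obtain an equivalence $(\widetilde F,\widetilde\alpha)$ from a neighbourhood $B$ of $p$ onto a neighbourhood of $p'$. It agrees with $(F,\alpha)$ on $U\cap B$.

*Step 4: verification of (6.1).* For $f\in C_c^\infty(\mathcal O)$, the function

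$$w_f=G_1^-f-\widetilde\alpha\,(G_2^-f)\circ\widetilde F$$

vanishes on $U\cap B$ and satisfies $P_1w_f=f-\widetilde\lambda\widetilde\alpha\,f\circ\widetilde F$.

Choose a short thin tube $Z\subset\mathcal O$ around $z_0$, and shrink $B$, so that:

- $Z$ is disjoint from $B$ and from $\widetilde F(B)$;
- for $x\in B$, every line of $Z$ starts outside, and ends inside, both $J_1^+(x)$ and $J_2^+(\widetilde F(x))$.

If $f\in C_c^\infty(Z)$, then $P_1w_f=0$ on $B$. By Lemma 2.1, $w_f=0$ after shrinking $B$ independently of $f$. By (4.3),

$$J_1^+(x)\cap Z=J_2^+(\widetilde F(x))\cap Z,\qquad x\in B .$$

Suppose that $x$ or $\widetilde F(x)$ lies in $\mathcal O$. Then (6.2) at that point, together with Lemma 4.2, gives $\widetilde F(x)=x$. By (4.2) and (H), $\widetilde\alpha(x)=I$. Also $\widetilde\lambda(x)=1$, since $\widetilde F$ is the identity near $x$.

Hence $P_1w_f=0$ on $B$ for every $f\in C_c^\infty(\mathcal O)$. A second application of Lemma 2.1 gives (6.1) on a neighbourhood of $p$ independent of $f$. ∎

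**Theorem 6.2.** *Assume (H).*

*(a) Let $t$ be a continuous Cauchy time function on $M_1$. If $\{t=t_0\}\subset D$, then $V_1\cap\{t\ge t_0\}\subset D$.*

*(b) Suppose also that $G_1^+f=G_2^+f$ on $\mathcal O$ for all $f\in C_c^\infty(\mathcal O)$. Let $\rho\in C^\infty(M_1)$ be null-convex on $\{\rho>0\}\setminus\mathcal O$, with $\{\rho\ge\kappa\}\setminus\mathcal O$ compact for all $\kappa>0$. Then $\{\rho>0\}\subset D$.*

*Proof.* (a) The set $\mathcal B=\{t\ge t_0\}\setminus D$ is closed and lies in $\{t>t_0\}$. Its intersection with the causal past of any point is compact.

Suppose $x\in\mathcal B\cap V_1$, and let $p_0$ minimize $t$ on $\mathcal B\cap J^-(x)$. Then $p_0\in V_1$ and $\mathcal B\cap J^-(p_0)=\{p_0\}$. As $p_+$ decreases to $p_0$ along a timelike curve, the compact sets $\mathcal B\cap J^-(p_+)$ shrink to $p_0$. Fix $p_+$ so that this set and $p_+$ lie in a causally convex open subset of a convex normal neighbourhood of $p_0$, contained in $V_1\cap\{t>t_0\}$.

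Let $\rho$ be the squared Lorentzian distance to $p_+$. It attains a positive maximum on $\mathcal B\cap J^-(p_+)$, at some point $p\in I^-(p_+)$. Near $p$, the function $\rho$ is smooth with timelike differential. The set $\{\rho>\rho(p)\}$ is the past side and lies in $D$. By Proposition 6.1(A), $p\in D$, a contradiction.

(b) Suppose the conclusion fails. Then $\rho$ attains a positive maximum on $M_1\setminus D$, at some point $p$. Thus $U=\{\rho>\rho(p)\}\subset D$. The level set through $p$ is timelike, so a future timelike curve from $p$ enters $U$. Hence $p\in V_1$.

Put $D'=\mathcal O\cup U$. A smooth solution of $P_1w=0$ or $P_1^*w=0$ on $D'$ that vanishes on $\mathcal O$ vanishes identically. Otherwise, by compactness, $\rho$ would attain a maximum on its support, contradicting Lemma 2.1.

Let $K^\pm:C_c^\infty(D')\to C^\infty(D')$ be the difference between $G_1^\pm$ and the operator $G_2^\pm$ transported by $(F,\alpha)$. Then $P_1K^\pm=0$ and $P_1^*(K^\pm)^*=0$. The adjoint also maps into $C^\infty(D')$, since it is a difference of Green operators.

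If $f\in C_c^\infty(\mathcal O)$, then $K^\pm f$ vanishes on $\mathcal O$, and hence on $D'$. By duality, for every $h\in C_c^\infty(D')$ the function $(K^\pm)^*h$ vanishes on $\mathcal O$, and hence on $D'$. So $K^\pm=0$, which gives (6.3). By Proposition 6.1(B), $p\in D$, a contradiction. ∎

## 7. Boundary data and proofs of the theorems

### 7.1. Reduction to interior measurements

The first lemma is the usual boundary determination [LU, SY]. We include the computation to cover matrix coefficients.

**Lemma 7.1.** *Let $\Gamma$ be open in the boundary, and suppose $\Lambda_1f=\Lambda_2f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma)$. One can change each $P_j$ by an equivalence $(\mathrm{id},\alpha_j)$, trivial on the boundary, so that the coefficients in boundary normal coordinates agree to infinite order on $\Gamma$. These changes preserve self-adjointness.*

*Proof.* In boundary normal coordinates $(y,r)$, with $r\ge0$, write $g=dr^2+k_r$. Multiplying $g$ by $1+\psi(y)r^l$ changes $k_r$, in the new normal coordinates, by $\psi r^lk_0+O(r^{l+1})$. By induction and Borel's lemma, a conformal factor $1+O(r^2)$ therefore achieves

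$$\partial_r^l\log|\det k_r|\,\big|_{r=0}=0\qquad\text{for all }l\ge2.\tag{7.1}$$

Parallel transport along the normals, which is unitary if $A^*=-A$, then achieves $A(\partial_r)=0$ near the boundary. Now

$$P=\partial_r^2+\varkappa\,\partial_r+P_{k_r,A,q},\qquad\varkappa=\tfrac12\partial_r\log|\det k_r| .$$

Write $\langle\cdot,\cdot\rangle=k^{-1}$, and work microlocally near the boundary covector $\eta=dt$, which is timelike for both metrics. Solve

$$\partial_r\mathcal Q+\mathcal Q^2+\varkappa\mathcal Q+P_{k_r,A,q}\equiv0$$

for a tangential pseudodifferential operator with symbol $b_1+b_0+\cdots$. Here $b_1$ is scalar and $b_1^2=\langle\eta,\eta\rangle$. Choose the root for which the rays of $\partial_ru=\mathcal Qu$ leave the boundary towards the future. This equation gives the outgoing parametrix, so $\Lambda\equiv-\mathcal Q|_{r=0}$ microlocally. The data thus determine every $b_{1-l}$ at $r=0$. In particular they determine $k_0$.

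Give $\partial_r^lk$, $\partial_r^{l-1}A$ and $\partial_r^{l-2}q$ the weight $l$. The symbol recursion gives, for $l\ge1$,

$$(-2b_1)^{l-1}b_{1-l}=-\frac{(\partial_r^lk^{-1})(\eta,\eta)}{4\langle\eta,\eta\rangle}-\frac12\partial_r^{l-1}\varkappa-\frac{i\langle\partial_r^{l-1}A,\eta\rangle}{b_1}+\partial_r^{l-2}q+\cdots .$$

The term with $q$ is absent for $l=1$. The dots involve only jets of lower weight and their tangential derivatives.

Suppose the jets of weight less than $l$ agree on $\Gamma$. Since $b_1$ is not a rational function of $\eta$, we get $\Delta\partial_r^{l-1}A=0$. With $K=\Delta\partial_r^lk^{-1}$, the remaining terms give

$$K(\eta,\eta)I=\big((\operatorname{tr}_kK)I+4\Delta\partial_r^{l-2}q\big)\langle\eta,\eta\rangle .$$

Take the trace of these quadratic forms in $\eta$. For $l=1$ we get $(m-2)\operatorname{tr}_kK=0$. For $l\ge2$, condition (7.1) gives $\operatorname{tr}_kK=0$, and so $\Delta\partial_r^{l-2}q=0$. In both cases $K=0$, which completes the induction. ∎

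**Lemma 7.2.** *Suppose $\Lambda_1=\Lambda_2$. After the changes in Lemma 7.1, the operators extend to globally hyperbolic spacetimes $\widetilde M_j=M_j\sqcup\mathcal O$, where $\mathcal O$ is a common tube with inextendible lines. The function $t$ extends to a continuous Cauchy time function. On $\mathcal O$ we have $P_1=P_2$, and $G_1^+f=G_2^+f$ for all $f\in C_c^\infty(\mathcal O)$. Self-adjointness can be preserved.*

*Proof.* Attach $\mathcal O=\partial M\times\{r<0\}$ using normal coordinates, and extend the common jets by Borel's lemma. On $\mathcal O$ take $g=dr^2+k_r$, with $k_r=k_0$ for $r\le-1$. Choose $k_r$ so close to $k_0$ that both $dt$ and the $k_0$-gradient of $t$ remain timelike. The future-directed integral curves of that gradient are the lines of the tube.

The function $t$ is continuous, and it is smooth and temporal on each side of $\partial M$. On bounded intervals of $t$, causal curves parametrized by $t$ have bounded speed in a complete Riemannian metric. So $t$ is a Cauchy time function.

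Given $f$, let $u_2$ be the forward solution in $M_2$ with Dirichlet data $G_1^+f|_{\partial M}$. By causality, $\Lambda_1=\Lambda_2$ also on data that merely vanish for $t\ll0$. So $u_2$ and $G_1^+f|_{\mathcal O}$ have matching Cauchy data. They glue to the retarded solution $G_2^+f$. ∎

### 7.2. Proof of Theorem 1

Apply Lemma 7.2, making the same choices for both operators in $\{t<-1\}$. Since $(G_P^+)^*=G_{P^*}^-$, the adjoints $P_j^*$ satisfy (H). We claim that their set $D$ contains $\{t<-T\}$ for some $T$.

For $f\in C_c^\infty(\mathcal O)$, consider $G^-_{P_1^*}f-G^-_{P_2^*}f$ on $\{t<-1\}$. It solves the homogeneous equation and vanishes on $\mathcal O$. Undoing the normalization gives a solution $w$ of the stationary adjoint equation in $M\cap\{t<-1\}$ that vanishes to infinite order on the boundary. Extend $w$ by zero, and extend the coefficients stationarily, slightly across $\partial N$.

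Tataru's theorem [T] states that, for time-independent coefficients with $\partial_t$ timelike, unique continuation holds across every noncharacteristic hypersurface. His estimate applies componentwise to our systems, because time-independent lower order terms commute with its Gaussian multiplier in $D_t$.

Since $N$ is connected and has boundary, there is a smooth function $\psi:N\to[0,1]$ without critical points. Its differential is spacelike, because it annihilates $\partial_t$. Put

$$\rho=\psi-\varepsilon^2(t-t_0)^2,\qquad t_0<-1-1/\varepsilon .$$

The set $\{\rho\ge0\}$ is compact in $M\cap\{t<-1\}$ and contains the slice $\{t=t_0\}$. For small $\varepsilon$, independent of $t_0$, the covector $d\rho$ is spacelike on this set. If $\operatorname{supp}w$ met it, a maximum of $\rho$ on $\operatorname{supp}w$ would contradict Tataru's theorem.

Hence $w=0$ for $t<-T$, with $T$ independent of $f$. By stationarity, every point with $t<-T$ is visible if $T$ is large. This proves the claim, with the trivial equivalence on $\{t<-T\}$.

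By Theorem 6.2(a), $D=J_1^-(\mathcal O)$. Exchanging the indices, and using (6.2) and Lemma 4.2, shows that $F$ maps $D$ onto $J_2^-(\mathcal O)$.

Since $P_{g,A,q}^*=P_{g,-A^*,q^*}$, replacing $\theta$ by $(\theta^*)^{-1}$ in (1.1) gives an equivalence from $P_1$ to $P_2$. It is trivial on $\mathcal O$, and hence on $\partial M$. Restrict it to $J_1^-(\mathcal O)\cap M=J_1^-(\partial M)$ and undo the normalizations. ∎

### 7.3. Proof of Theorem 2

Apply Lemma 7.1. Extend both operators near $p$ by the same self-adjoint operator on the exterior $U=\{r<0\}$. The function $\rho=-r$ is null-convex at $p$.

Let $X$ be a small cap at $p$, and let $X'=\{-\varepsilon<t<2\varepsilon-|y|/2\}$ in the same coordinates. For $f\in C_c^\infty(U\cap X)$, let $u$ be the retarded solution of $P_1u=f$ in $X'$. Multiply its boundary trace by a cutoff equal to $1$ on $X$ and to $0$ near the top of $X'$. This gives $h\in C_c^\infty(\Gamma)$.

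Let $w_j$ be the forward solution in $M_j$ with Dirichlet data $h$. Causal curves between points near $p$ stay near $p$, so $w_j$ vanishes near the base of $X$. By uniqueness for the mixed problem, $w_1=u$ in $X\cap M_1$. Since $\Lambda_1h=\Lambda_2h$ on $\Gamma$, the functions $u|_U$ and $w_2$ glue to the retarded solution for $P_2$ in $X$.

Thus $G_1^+f=G_2^+f$ on $U\cap X$. By self-adjointness the same holds for $G^-$. Lemma 5.2 gives an equivalence that is trivial on $U$. Restrict it to $M_1$ and undo the normalizations. ∎

### 7.4. Proof of Theorem 3

By Lemma 7.2 and self-adjointness, both $G^+$ and $G^-$ agree on $\mathcal O$. Extend $\rho$ smoothly to $\widetilde M_1$. Theorem 6.2(b) gives $W\subset D$. If $W$ contains a slice of $M_1$, then $D\supset W\cup\mathcal O$ contains the corresponding slice of $\widetilde M_1$, and Theorem 6.2(a) applies. Since $F$ is injective and trivial on $\mathcal O$, it maps $D\cap M_1$ into $M_2$ and is trivial on the boundary. Undoing the normalizations completes the proof. ∎

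### 7.5. Proof of the Addendum

Let $P_j=\Box_{g_j}$. By (1.1), $\Box_{g_1}(c-1)=0$, and $c-1$ has zero Cauchy data on the boundary.

In Theorem 1, $c=1$ for $t\ll0$, so $c=1$ on $V_1$ by uniqueness for the mixed problem. In Theorems 2 and 3, extend $c-1$ by zero. It vanishes near $p$ by Lemma 2.1, or on $W$ by the maximum argument in Theorem 6.2(b). The mixed problem then covers $V_1\cap\{t>t_0\}$.

Now let $g_1=g_2$, and normalize and extend the two metrics in the same way. In Theorems 1 and 3, (6.2) and Lemma 4.2 give $F=\mathrm{id}$. In Theorem 2, the phases used as coordinates in Lemma 3.1 coincide, so again $F=\mathrm{id}$. Then (1.1) gives $c=1$. ∎

### 7.6. Proof of Theorem 4

(a) Orient both metrics by $\partial_t$ outside $Q$, and take $\mathcal O=\mathbb R\times\{|y|>1\}$. By strong causality, a future-inextendible causal curve eventually leaves $Q$ for good. It therefore reaches $\{t>T\}$, from where $\mathcal O$ can be reached. So $V_j=\mathbb R^m$.

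For $f\in C_c^\infty(\mathcal O)$, replace $G_1^-f$ inside $Q$ by a $g_2$-solution with the same Cauchy data. The result solves $\Box_{g_2}u=f$. It is supported in $J_1^-(Q\cup\operatorname{supp}f)=J_2^-(Q\cup\operatorname{supp}f)$, so it equals $G_2^-f$.

Thus (H) holds and $D\supset\mathbb R^m\setminus Q$, with the trivial equivalence there. Apply Theorem 6.2(a), starting from a level of a Cauchy time function below $Q$. This gives $D=\mathbb R^m$, and $F$ is onto by symmetry. Finally, $c-1$ is a compactly supported solution of the wave equation, so $c=1$.

(b) The adjoints satisfy (H). Repeat the proof of Theorem 1, with a function $\psi:N\to[0,1]$ whose critical points all lie in $\omega$. ∎
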